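\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bd}{\partial}
\newcommand{\id}{\mathit{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\kk}{\mathbf{k}}

\begin{document}

\title[Orderability of quotient spaces]{Orderability and quasimorphisms for contactomorphisms of quotient spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
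We prove that a closed contact manifold is orderable, and carries contact spectral invariants, whenever it is filled by the quotient of a symplectic manifold by a non-free action of a discrete group. Cant, Kilgore and Zhang proved this for finite groups and aspherical fillings; we make no assumption on spheres. Consequently every prequantization space with non-contractible fibre is orderable, whatever its base. For Liouville fillings with a non-free action and vanishing symplectic cohomology, we also construct a Givental-type index which is a quasimorphism. Both results come from counting closed holomorphic curves through a fixed point modulo a prime.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $Y$ is a closed cooriented contact manifold of dimension $2n-1$. We study those $Y$ which bound a quotient in the following sense.

\begin{definition}\label{def:filling}
Let $G$ be a discrete group. A \emph{weak $G$-filling} of $Y$ is a connected symplectic manifold $(W,\omega)$ with a proper symplectic $G$-action, which is the union of an invariant \emph{core} with compact quotient and an invariant \emph{end} $[1,\infty)\times \bd W$, such that:
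\begin{itemize}
\item $G$ acts on the end through a free action on $\bd W$, and $\bd W/G=Y$;
\item $\omega=d(r\alpha)+\sigma$ on the end, where $r\in[1,\infty)$, and the contact form $\alpha$ and the closed $2$-form $\sigma$ are pulled back from $Y$.
\end{itemize}
If $G$ is finite and $\sigma=0$, we call $W$ a \emph{$G$-filling}.\footnote{This is the notion of \cite{CKZ}, except that $W$ is connected. A disconnected filling can be replaced by one component, and $G$ by the stabilizer of that component. The term $\sigma$ allows for weak fillings, as in \cite{MNW}.} It is \emph{aspherical} if $\omega$ vanishes on $\pi_2(W)$.
\end{definition}

Cant, Kilgore and Zhang \cite{CKZ} proved that $Y$ is orderable if it has an aspherical $G$-filling on which $G$ does not act freely. We show that the failure of freeness is enough by itself.

\subsection{Background}

Let $\GG$ be the universal cover of the identity component of $\mathrm{Cont}(Y)$. Write $\varphi\le\psi$ if some path in $\GG$ from $\varphi$ to $\psi$ is generated by a non-negative contact Hamiltonian. Following Eliashberg and Polterovich \cite{EP}, $Y$ is \emph{orderable} if $\le$ is a partial order. By \cite{EP} this is equivalent to the absence of contractible positive loops. The spheres $S^{2n-1}$, $n\ge2$, are not orderable \cite{EKP}.

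A \emph{discriminant point} of $\varphi\in\GG$ is a fixed point of the underlying contactomorphism at which $\varphi^*\alpha=\alpha$. It is \emph{$W$-contractible} if its trajectory lifts to a loop in $\bd W$ which is contractible in $W$. The elements having a discriminant point form the \emph{discriminant}, and those having a $W$-contractible one form a subset $\Disc_W$. Both sets are closed and invariant under conjugation.

For a Reeb flow $R$, we write $R_s\in \GG$ for its time-$s$ element. A \emph{spectral invariant} is a function $c_R:\GG\to\R$ with these properties:
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} \emph{(spectrality)} $\varphi^{-1}R_{c_R(\varphi)}$ lies on the discriminant;
\item\label{R2} \emph{(monotonicity)} $\varphi\le\psi$ implies $c_R(\varphi)\le c_R(\psi)$;
\item\label{R3} \emph{(continuity from above)} $c_R(P_s\varphi)\to c_R(\varphi)$ as $s\to0+$, for every positive isotopy $P_s$;
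\item\label{R4} \emph{(normalization)} $c_R(\id)=0$;
\item\label{R5} \emph{(sub-additivity)} $c_R(\varphi\psi)\le c_R(\varphi)+c_R(\psi)$.
\end{enumerate}
Property \ref{R1} gives every $\varphi$ a translated point in the sense of Sandon \cite{Sandon}. A \emph{Givental index} is a function $\mu:\GG\to\Z$ which:
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} is monotone;
\item\label{G2} is continuous from above;
\item\label{G3} vanishes at $\id$;
\item\label{G4} is unbounded above;
\item\label{G5} is constant on path components of the complement of the discriminant.
\end{enumerate}

These lists are taken from \cite{CKZ}, where equivariant Floer cohomology is used to prove two theorems about aspherical $G$-fillings with a non-free action. Spectral invariants exist \cite[Theorem 1.10]{CKZ}. A Givental index exists if, in addition, the symplectic cohomology $\mathrm{SH}(W;\Z/p)$ vanishes for a prime $p$ dividing the order of a stabilizer \cite[Theorem 1.11]{CKZ}.

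Givental's original index on $\R P^{2n-1}$ \cite{Givental} has a further property, which is not established in \cite{CKZ}. It is a \emph{quasimorphism}: $\mu(\varphi\psi)-\mu(\varphi)-\mu(\psi)$ is bounded. Monotone quasimorphisms have since been found on lens spaces and on certain prequantizations of monotone toric manifolds \cite{BZ,GKPS,Zapolsky}. These examples have finite fundamental group, as noted in \cite[\S1.4]{Zhang}.

Orderability of prequantization spaces was already studied in \cite{EP}. The known criteria restrict the base. It is aspherical in \cite{AFM,CKZ}, monotone toric in \cite{BZ,Zapolsky}, and subject to conditions relating $c_1$ and the symplectic class on spheres in \cite{BKK}.

\subsection{Main results and examples}

\begin{theorem}\label{thm:A}
Suppose $Y$ has a weak $G$-filling $W$ on which $G$ does not act freely. Then every Reeb flow $R$ on $Y$ has a spectral invariant $c_R$ satisfying \ref{R1} through \ref{R5}, and $\varphi^{-1}R_{c_R(\varphi)}\in\Disc_W$ for all $\varphi$. In particular $Y$ is orderable, and every contactomorphism isotopic to the identity has a translated point for every contact form.
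\end{theorem}

This removes from \cite[Theorem 1.10]{CKZ} the assumptions that $W$ is aspherical, that $G$ is finite and that $\sigma=0$. Our second theorem upgrades \cite[Theorem 1.11]{CKZ} to a quasimorphism.

\begin{theorem}\label{thm:B}
Let $W$ be an aspherical $G$-filling of $Y$. Suppose a subgroup of $G$ of prime order $p$ has an isolated fixed point, and $\mathrm{SH}(W;\Z/p)=0$. Then there is a quasimorphism $\mu:\GG\to\Z$ satisfying \ref{G1} through \ref{G5}, which is constant on the path components of $\GG\setminus\Disc_W$.

The homogenization of $\mu$ is non-zero and monotone, and it vanishes on isotopies supported in a displaceable compact set.
\end{theorem}

Here $\mathrm{SH}$ is generated by contractible orbits. The fixed set of a non-trivial subgroup is a closed symplectic submanifold, so it is finite when $\omega$ is exact. \emph{For Liouville fillings, the hypotheses of Theorem \ref{thm:B} are therefore exactly those of \cite[Theorem 1.11]{CKZ}.}

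\subsubsection{Prequantization spaces}

Let $(B,\omega_B)$ be a closed connected symplectic manifold, and let $Y\to B$ be a principal $\R/\Z$-bundle with a connection form $\alpha$ of curvature $\omega_B$. By the homotopy sequence, the fibre is non-contractible in $Y$ if and only if $\omega_B(\pi_2(B))\ne\Z$. This holds, for instance, when $[\omega_B]$ is a non-primitive integral class.

\begin{corollary}\label{cor:preq}
Every prequantization space with non-contractible fibre has a weak $G$-filling with non-free action. It is therefore orderable, has translated points, and carries spectral invariants for all Reeb flows. It also carries a Givental index.
\end{corollary}

The proof is in \S\ref{sec:preq}. The standard sphere shows that the hypothesis on the fibre cannot be omitted.

\subsubsection{Stabilizations}

Let $\Z/p$ act on a Liouville manifold $V$, preserving the Liouville form, with a non-empty finite fixed set. The diagonal action on $V\times\C^d$, $d\ge1$, satisfies the hypotheses of Theorem \ref{thm:B}, since $\mathrm{SH}(V\times\C^d)=0$ by \cite{Oancea}. Hence the stabilized cotangent bundles and Milnor fibres of \cite[\S1.2]{CKZ} all give monotone quasimorphisms. The action of $\pm1$ on $T^*S^1\times \C$ gives one for $\R P^3\#\R P^3$.

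\subsubsection{Connected sums}

Let $n\ge2$ and let $V$ be a strong filling of $Y'$. Join two copies of $V$ to antipodal points of the sphere in $\C^n$ by Weinstein $1$-handles. The result is a $\Z/2$-filling of $\R P^{2n-1}\#Y'$ with one fixed point, so Theorem \ref{thm:A} applies. If $V$ is subcritical Weinstein then so is this filling, and Theorem \ref{thm:B} applies by \cite{Cieliebak}. For $n\ge 3$ we obtain monotone quasimorphisms on contact manifolds with fundamental group $\Z/2*\Gamma$, for every finitely presented group $\Gamma$.

\begin{remark}[Limits of the results]
The hypotheses left in Theorem \ref{thm:A} cannot be dropped. Non-freeness is needed, as $W=\C^n$ with the trivial group shows. One also cannot replace $W/G$ by an arbitrary singular symplectic orbifold: cutting the symplectization of $S^{2n-1}$ along the Reeb flow with weights $(2,1,\dots,1)$ gives such a filling of the non-orderable sphere.

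We do not know whether Theorem \ref{thm:B} holds without asphericity or without an isolated fixed point. We also do not decide which prequantization spaces with contractible fibre are orderable.
\end{remark}

\subsection{Holonomies of admissible connections}

Fix a weak $G$-filling $W$. Write $\varphi\preceq\psi$ if one can pass from $\varphi$ to $\psi$ by finitely many smooth paths, each of which is non-negative or disjoint from $\Disc_W$. In \S\ref{sec:connections} we define a subset $\PP_h\subset\GG$ for each $h\ge 0$. It consists of the boundary holonomies of certain connections on a surface of genus $h$. Both main theorems are formal consequences of the following.

\begin{theorem}\label{thm:structure}
The sets $\PP_h$ have these properties.
\begin{enumerate}[label=(\alph*)]
\item\label{Sa} They are conjugation invariant, $\id\in\PP_0$, $\PP_h\PP_{h'}\subset\PP_{h+h'}$, and every commutator lies in $\PP_1$.
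\item\label{Sb} If $\varphi\preceq\psi$, then $\varphi^{-1}\psi\in\PP_1$, and $\varphi\in\PP_h$ implies $\psi\in\PP_h$.
\item\label{Sc} Under the hypotheses of Theorem \ref{thm:A}, $R_{-\epsilon}\notin\PP_0$ for every Reeb flow $R$ and every $\epsilon>0$.
\item\label{Sd} Under the hypotheses of Theorem \ref{thm:B}, let $R$ be the Reeb flow of $\alpha$. There is $C>0$ such that $R_s\in\PP_h$ implies $s\ge -Ch$.
\end{enumerate}
\end{theorem}

The idea behind \ref{Sc} is short. If it fails, we obtain a Cauchy--Riemann equation for null-homologous spheres in $W$ whose solutions cannot go far into the end. Count the solutions through a point. The count is $0$ for a distant point. For a point fixed by $\Z/p$ it is $\pm1$ modulo $p$, because the constant map is the only symmetric solution. Part \ref{Sd} is a version of this argument in higher genus.

We use no Floer theory for Theorem \ref{thm:A}. Sphere bubbles are handled by the global Kuranishi charts of Abouzaid, McLean and Smith \cite{AMS1,AMS2} and the integer counts of Bai and Xu \cite{BX}. Theorem \ref{thm:B} uses only classical transversality and gluing.

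Several ideas are borrowed. That a fixed point should force orderability through $\Z/p$-localization is the insight of \cite{CKZ}, although we use none of its results. Curves through orbifold points of fillings are counted in \cite{Zhou,GZ}. The passage from positive loops to fibrations over $S^2$ is in \cite{EP}. Bounding commutator length by connections on surfaces is due to Entov \cite{Entov}, who credits the idea to Lalonde. Our estimates adapt ideas of \cite{MU,UZ}, and \S\ref{sec:quasi} is a one-sided form of Bavard duality \cite{Bavard}.

\subsection{Definition of the invariants}

The spectral invariant is:
\begin{equation}\label{eq:cR}
c_R(\varphi):=\inf\{s:\varphi^{-1}R_s\in\PP_0\}.
\end{equation}
For $\mu$ we start from the function:
\begin{equation}\label{eq:ell}
\ell(\varphi):=\inf\{s+Ch:\varphi^{-1}R_s\in\PP_h\},
\end{equation}
with $C$ as in \ref{Sd}. The Hahn--Banach theorem yields a homogeneous quasimorphism below $\ell$, and $\mu$ is a bounded modification of it. The axioms are checked in \S\ref{sec:axioms}.

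\section{Admissible connections}\label{sec:connections}

\subsection{Connections and curvature}

Let $SY=(0,\infty)\times Y$ with $\lambda=r\alpha$. We identify contact Hamiltonians with $1$-homogeneous functions $H$ on $SY$, and define $X_H$ by $d\lambda(\cdot,X_H)=dH$. Then $\lambda(X_H)=H$. All these objects lift to the cover $(0,\infty)\times\bd W$.

A \emph{connection} on a compact connected oriented surface $\Sigma$ is a $1$-form $A$ with values in contact Hamiltonians. In oriented coordinates $(t,s)$, write $A=H\,dt+K\,ds$. Its \emph{curvature} is:
\[
F_A=\big(\bd_sH-\bd_tK+d\lambda(X_K,X_H)\big)\,dt\wedge ds .
\]
For a map $u:\Sigma\to SY$, put $Du=du-X_A(u)$. Expanding gives:
\begin{equation}\label{eq:identity}
d\lambda(D_tu,D_su)\,dt\wedge ds+F_A(u)=u^*d\lambda-d(A(u))=d(\lambda(Du)).
\end{equation}

Integrating $X_A$ along a loop gives a contact isotopy, whose class in $\GG$ is the \emph{holonomy}. A gauge transformation $\Sigma\to\GG$ conjugates holonomies. It preserves the sign of the curvature, by \eqref{eq:identity}. A \emph{boundary holonomy} is taken with the surface on the right; thus on $\{s\le1\}$ we traverse $\{s=1\}$ in the direction of $\bd_t$.

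\begin{definition}
A connection is \emph{admissible} if it is flat near $\bd\Sigma$, and there are finitely many disjoint annuli $N\cong \R/\Z\times[0,1]$ in the interior of $\Sigma$ such that:
\begin{itemize}
\item $F_A\ge0$ outside the annuli;
\item on each annulus, no circle $\R/\Z\times\{s\}$ has its holonomy in $\Disc_W$.
\end{itemize}
We let $\PP_h$ be the set of elements conjugate to the boundary holonomy of an admissible connection on a surface of genus $h$ with one boundary circle.
\end{definition}

\subsection{Cutting and pasting}

A flat connection on a collar is determined up to gauge by its holonomy. So two boundary circles with mutually inverse boundary holonomies can be glued. The result is a connection on a principal $\GG$-bundle. Since $\GG$ is simply connected, every such bundle over a surface is trivial, and we again obtain a connection in the above sense. Gluing preserves admissibility. We use three kinds of pieces.

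\emph{Flat pieces.} Every homomorphism $\pi_1(\Sigma)\to\GG$ comes from a flat connection. In particular, elements with product $\id$ are the boundary holonomies of a flat sphere with holes, and any commutator is the boundary holonomy of a flat one-holed torus.

\emph{Cylinders.} Let $\varphi_s$ be a smooth path in $\GG$, stationary near its ends, with Hamiltonian $k_s$. Represent it by isotopies $\varphi_{s,t}$ which equal $\id$ near $t=0$ and are independent of $t$ for $t\ge1/2$. Let $H$ and $K$ generate $\varphi_{s,t}$ in the $t$ and $s$ directions. As in \cite{CKZ}, choose a non-increasing function $\rho(t)$ equal to $1$ for $t\le1/2$ and to $0$ near $t=1$. Then $A=H\,dt+\rho K\,ds$ is a connection on $\R/\Z\times[0,1]$. It has holonomy $\varphi_s$ along the $s$-th circle, and curvature $-\rho'(t)k_s\,dt\wedge ds$. It is admissible if the path is non-negative or avoids $\Disc_W$.

\emph{Reeb discs.} Let $H>0$ generate a Reeb flow $R$, let $T>0$, and let $\beta(s)$ increase from $0$ to $1$ and be constant near the ends. The connection $T\beta(s)H\,dt$ extends by zero over a disc. Its boundary holonomy is $R_T$. Its curvature is non-negative, and is positive over an open set.

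\begin{proof}[Proof of Theorem \ref{thm:structure}\ref{Sa} and \ref{Sb}]
For \ref{Sa}, use the flat disc, pair of pants and one-holed torus. If $\varphi\preceq\psi$, concatenating cylinders gives an admissible cylinder with boundary holonomies $\varphi^{-1}$ and $\psi$. Attaching it to a surface with boundary holonomy $\varphi$ proves the second claim of \ref{Sb}. Attaching both of its ends to a flat pair of pants proves the first.
\end{proof}

\subsection{The a priori estimate}\label{sec:estimate}

Choose a $G$-invariant $\omega$-tame almost complex structure $J$ on $W$ which is of contact type for large $r$. This means that it is dilation invariant, is $d\lambda$-compatible, preserves $\xi=\ker\alpha$, and satisfies $d\log r\circ J=-\alpha$. Such a structure is tamed by $d\lambda+\sigma$ for large $r$. After enlarging the core and dividing $\omega$ and $r$ by a constant, we may assume $J$ is of contact type on the whole end.

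Extend $r$ by $1$ over the core. Fix a metric on $W$, invariant under $G$ and $J$, which equals $r^{-1}d\lambda(\cdot,J\cdot)$ on the end. By cocompactness there is $c>0$ with:
\[
\omega(v,Jv)\ge c\,r|v|^2\quad\text{for all }v\in TW.
\]

Let $\chi(r)$ be a cut-off function equal to $0$ for $r\le2$ and to $1$ for $r\ge3$. Given a connection $A$, set $\XX=\chi X_A$. This is a $1$-form on $\Sigma$ with values in bounded $G$-invariant vector fields on $W$. For $u:\Sigma\to W$ we now write $Du=du-\XX(u)$, and we consider the equation:
\begin{equation}\label{eq:CR}
Du\circ j=J\circ Du .
\end{equation}

\begin{lemma}\label{lem:loop}
Let $N$ be one of the annuli of an admissible connection. There is a constant $C$ such that every $s\in[0,1]$ and every contractible loop $\gamma$ in $W$ satisfy:
\[
\max r(\gamma)\le C(1+\delta^2),\quad\text{where }\delta^2=\int_0^1 r(\gamma)\,|\dot\gamma-\XX_{(t,s)}(\bd_t)|^2\,dt .
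\]
\end{lemma}

\begin{proof}
The function $w=\sqrt{r(\gamma)}$ satisfies $|\dot w|\le w|\dot\gamma-\XX(\bd_t)|+Cw$. By Gr\"onwall's inequality, $\max w\le C(\min w+\delta)$.

If the lemma fails, there is therefore a sequence $(s_i,\gamma_i)$ along which $\min w_i/(1+\delta_i)\to\infty$. These loops lie in $\{r\ge3\}$, and $\dot\gamma_i-X_A(\bd_t)\to0$ in $L^2$. Use $G$ and the dilations to move $\gamma_i(0)$ into a compact subset of $(0,\infty)\times\bd W$. A subsequence then converges uniformly to a closed orbit of $X_A(\bd_t)$ over some circle $\R/\Z\times\{s\}$. Its projection to $\bd W$ is contractible in $W$, since the $\gamma_i$ are. So the holonomy of this circle lies in $\Disc_W$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:estimate}
Let $A$ be an admissible connection on a closed surface $\Sigma$. Suppose $F_A>0$ over the closure of an open disc $U$ disjoint from the annuli. Then there are a complex structure $j$ on $\Sigma$ and a number $r_1$ with the following property. Every solution of \eqref{eq:CR} which is trivial on $\pi_1$ and has $\int u^*\omega\le0$ satisfies $r(u)\le r_1$.
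\end{proposition}

\begin{proof}
Let $e(u)=\omega(D_tu,D_su)\,dt\wedge ds$. It is non-negative for solutions.

\emph{Step 1: choice of $j$.} On each annulus $N$, declare $t+iLs$ to be holomorphic, where $L$ is large. Then $D_su=LJD_tu$, so $e(u)\ge cL\,r|D_tu|^2dt\wedge ds$. The coefficient of $F_A$ is bounded by a multiple of $r$, and the loops $u(\cdot,s)$ are contractible. Lemma \ref{lem:loop} gives:
\[
\int_N\chi\,|F_A(u)|\le C_1+\frac{C_1}{L}\int_Ne(u),
\]
with $C_1$ independent of $L$. Fix $L\ge4C_1$, extend $j$ over $\Sigma$, and fix a conformal metric. From now on constants may depend on these choices, but not on $u$.

\emph{Step 2: energy.} Define a $2$-form $Q(u)$ by:
\begin{equation}\label{eq:remainder}
e(u)+\chi F_A(u)=u^*\omega-d(\chi A(u))+Q(u).
\end{equation}
The terms quadratic in $du$ cancel, so $Q(u)$ is an affine function of $du$. Its coefficients are bounded on $\{r\le3\}$ by cocompactness. On $\{r\ge3\}$ only $\sigma$ contributes, by \eqref{eq:identity}, and $\sigma$ is bounded. Thus $|Q(u)|\le C(1+|Du|)$.

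Since $e(u)$ dominates a multiple of $r|Du|^2$, we get $\int Q(u)\le\frac14\int e(u)+C$. Now integrate \eqref{eq:remainder} and use Step 1. Outside the annuli $F_A\ge0$, and over $U$ it dominates a multiple of $r$. Hence:
\begin{equation}\label{eq:energy}
\int_\Sigma r(u)|Du|^2+\int_Ur(u)\le C .
\end{equation}

\emph{Step 3: an integral bound.} Let $w=\sqrt{r(u)}$. Then $|dw|\le w|Du|+Cw$. By \eqref{eq:energy}, $w|Du|$ is bounded in $L^2(\Sigma)$ and $w$ is bounded in $L^2(U)$.

Suppose $\|w_i\|_{L^2(\Sigma)}\to\infty$ along a sequence of solutions. The functions $w_i/\|w_i\|_{L^2}$ are bounded in $W^{1,2}$. A subsequence converges in $L^2$ to some $w_\infty\ge0$ of norm one, which vanishes on $U$ and satisfies $|dw_\infty|\le Cw_\infty$. Then $\log(w_\infty+\epsilon)$ is $C$-Lipschitz for every $\epsilon>0$. This forces $w_\infty=0$, a contradiction. So $w$ is bounded in $W^{1,2}$, and $r(u)=w^2$ is bounded in $L^2$.

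\emph{Step 4: a pointwise bound.} Where $r(u)>3$, put $\varrho=\log r(u)$. Equation \eqref{eq:CR} gives $-d\varrho\circ j=u^*\alpha+b(u)$. Here $b$ is a fixed $1$-form on $\Sigma$ whose coefficients are smooth functions on $\Sigma\times Y$. In a holomorphic chart $x+iy$, let $v=D_xu$, so that $D_yu=Jv$, and let $v_\xi$ be the component of $v$ in $\xi$. Then:
\[
\Delta\varrho=|v_\xi|^2+O(1+|v|),\qquad |d\varrho|^2=|v|^2-|v_\xi|^2+O(1+|v|).
\]
The sum of these is bounded below, so $\Delta r(u)\ge-Cr(u)$. It follows that $f=\max(r(u),4)$ satisfies $\Delta f\ge-Cf$ weakly on $\Sigma$. The local estimate for subsolutions \cite[Theorem 8.17]{GT} bounds $\sup f$ by a multiple of $\|f\|_{L^2}$. Step 3 finishes the proof.
\end{proof}

\section{Spheres through a fixed point}

In this section we prove Theorem \ref{thm:structure}\ref{Sc}. Stabilizers are finite, so we can fix a subgroup $\Pi\subset G$ of prime order $p$ and a point $q\in W$ fixed by $\Pi$. The fixed set $W^\Pi$ lies in the core, where $\XX=0$.

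Suppose, for a contradiction, that $R_{-\epsilon}\in\PP_0$. Attaching a Reeb disc gives a connection on $S^2$ to which Proposition \ref{prop:estimate} applies. Fix the resulting $j$ and $r_1\ge 1$.

\subsection{The moduli space}

On $S^2\times W$ consider the $G$-invariant almost complex structure:
\[
\tilde J(\zeta,v)=\big(j\zeta,\ J(v-\XX(\zeta))+\XX(j\zeta)\big).
\]
The projection to $S^2$ is holomorphic, and the holomorphic sections are the graphs of solutions of \eqref{eq:CR}. On the connected open set $M=S^2\times\{r<r_1+2\}$, the structure $\tilde J$ is tamed by $\Omega=\kappa\,\omega_{S^2}+\omega$ for a large constant $\kappa$.

Let $\mathscr{M}$ be the space of genus zero $\tilde J$-holomorphic stable maps to $S^2\times W$ in the class $[S^2\times\mathrm{pt}]$, with one marked point. Its virtual dimension is $2n+2=\dim M$.

\begin{lemma}\label{lem:moduli}
All curves in $\mathscr{M}$ lie in $\{r\le r_1\}$, and $\ev:\mathscr{M}\to M$ is proper. The points of $\mathscr{M}$ fixed by $\Pi$ are the marked constant sections with value in $W^\Pi$. These are regular, have no automorphisms, and $\ev$ is a local diffeomorphism near them.
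\end{lemma}

\begin{proof}
One component of a curve in $\mathscr{M}$ is the graph of a solution $u$. The others are $J$-holomorphic spheres in fibres. These have non-negative $\omega$-area, and the total $\omega$-area is zero, so $\int u^*\omega\le0$. Hence $r(u)\le r_1$. Non-constant $J$-holomorphic spheres lie in the core, by the maximum principle. This proves the first claim.

The curves have fixed $\Omega$-area, and $\{r\le r_1+1\}/G$ is compact. The monotonicity lemma therefore bounds their diameters, and Gromov compactness shows that $\ev$ is proper.

Suppose a stable map $v$ is fixed by a generator $a\in\Pi$. Then $a\circ v=v\circ\phi$ for an automorphism $\phi$ of the domain. Since $\phi$ commutes with the projection to $S^2$, it is the identity on the graph component. So $u$ takes values in $W^\Pi$, where $\XX=0$, and $u$ is $J$-holomorphic. Now every component has non-negative $\omega$-area, so every component is constant in $W$. By stability there is only one component.

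Near such a section $\tilde J$ is a product. The linearized operator is the standard $\bar\bd$ on the sum of $TS^2$ and a trivial bundle, so it is onto. The nearby curves are the marked constant sections.
\end{proof}

\subsection{A global Kuranishi chart}

\begin{proposition}\label{prop:chart}
Let $\mathscr{Z}\subset\mathscr{M}$ be a $\Pi$-invariant precompact open set. There are an effective almost complex orbifold $\mathscr{U}$, a complex orbibundle $\mathscr{E}\to\mathscr{U}$, a continuous section $S$ and a continuous map $\ev:\mathscr{U}\to M$, all $\Pi$-equivariant, such that:
\begin{itemize}
\item $\dim_\R\mathscr{U}-\operatorname{rank}_\R\mathscr{E}=2n+2$;
\item $S^{-1}(0)$ is equivariantly homeomorphic to $\mathscr{Z}$, compatibly with $\ev$;
\item near each $\Pi$-fixed point of $\mathscr{Z}$, the orbifold $\mathscr{U}$ is a manifold and, in a local trivialization of $\mathscr{E}$, the map $(S,\ev)$ is a local homeomorphism.
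\end{itemize}
\end{proposition}

\begin{proof}
This is the chart of \cite[\S6]{AMS1} and \cite[\S4]{AMS2}. See also \cite{BX} for the complex structures and \cite[\S5]{Hirschi} for groups acting on the target. Those papers take the target to be closed. We go through the construction to show that it uses only a neighbourhood of the curves in $\bar{\mathscr{Z}}$, and that $\Pi$ acts throughout.

\emph{Framings.} These curves lie in a precompact invariant open set $M'\subset M$. Perturbing and scaling $\Omega$ gives a Hermitian line bundle on $M'$ whose curvature form tames $\tilde J$. The tensor product $L$ of its $p$ translates carries a $\Pi$-action, and has an invariant taming curvature form $\Omega_L$. The degree $d$ of $L$ on a curve is locally constant, and we treat its values one at a time.

Let $\mathscr{F}$ be the space of one-pointed genus zero stable maps of degree $d$ to $\C P^d$ which lie in no hyperplane. It is a smooth quasi-projective variety with a universal curve $\mathscr{C}$, and $K=PU(d+1)$ acts on both. A stable map $v$ and a basis of $H^0(v^*L)$, up to scale, determine a point $\phi\in\mathscr{F}$ and identify the domain of $v$ with $\mathscr{C}_\phi$. Call the pair \emph{unitary} if the Gram matrix of the basis, for the $L^2$-product defined by $v^*\Omega_L$, is scalar. The unitary pairs with $v\in\bar{\mathscr{Z}}$ form a compact $K\times\Pi$-space with finite stabilizers.

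\emph{Thickening.} Consider inhomogeneous terms on $\mathscr{C}\times M'$ which are supported away from the nodes and the marked point. By compactness and the Peter--Weyl theorem, there is a finite-dimensional complex representation $V$ of $K\times\Pi$, with an equivariant linear map $\iota$ to such terms, which surjects onto the cokernel of the linearized operator at each of these unitary pairs. Let $\mathscr{T}$ be a small invariant neighbourhood of these pairs in the space of triples:
\[
(\phi\in\mathscr{F},\ v:\mathscr{C}_\phi\to M',\ e\in V)\quad\text{with}\quad\bar\bd v+\iota(e)=0 .
\]
For such a triple $v^*L\cong\phi^*\mathcal{O}(1)$, uniquely up to scale. So the Gram matrix is still defined up to scale. Let $S$, with values in $V\oplus i\mathfrak{k}$, consist of $e$ and the trace-free part of the logarithm of this matrix. After shrinking $\mathscr{T}$ we have $S^{-1}(0)/K=\mathscr{Z}$. An element $a\in\Pi$ acts by $(\phi,v,e)\mapsto(\phi,av,ae)$, and $S$ and $\ev$ are equivariant.

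\emph{Smoothing.} We quote two results.
\begin{enumerate}[label=(\roman*)]
\item The gluing theorem, \cite[Appendix B]{Pardon} and \cite[\S6]{AMS1}: near a triple at which the thickened equation is regular, $\mathscr{T}\to\mathscr{F}$ is a $K$-equivariant topological submersion with smooth fibres and a $C^1_{\mathrm{loc}}$ structure. This is a local statement about the given curve.
\item The smoothing theorem, \cite{Lashof} and \cite[\S4]{AMS1}: if a compact Lie group acts with finitely many orbit types on such a submersion over a smooth base, then the product of the total space with some representation has an invariant smooth structure. Its tangent bundle is stably the sum of the vertical tangent bundle, the tangent bundle of the base and that representation.
\end{enumerate}
We apply (ii) to $K\times\Pi$. No extension of (i) is needed for this. Indeed, by Lemma \ref{lem:moduli}, after shrinking $\mathscr{T}$ all stabilizers lie in $K$, except near constant sections. Near those the domains are smooth, and $\mathscr{T}$ is a smooth manifold with a smooth action by the implicit function theorem.

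The vertical tangent bundle is an index bundle of Cauchy--Riemann operators. Deforming them to their complex linear parts makes it stably complex, equivariantly. Now stabilize the chart: replace $\mathscr{T}$ by the total space of an equivariant vector bundle, add that bundle to the obstruction bundle, and add its tautological section to $S$. By stabilizing with complex bundles and one copy of $\mathfrak{k}$, we arrange that $\mathscr{T}$ is smooth, that the action is effective, and that $T\mathscr{T}/\mathfrak{k}$ and the obstruction bundle are complex. Put $\mathscr{U}=\mathscr{T}/K$.

Finally consider a constant section, before stabilization. It is regular, so $e$ is a submersion there. The locus $\{e=0\}$ consists of holomorphic curves with arbitrary bases, and on it the second component of $S$ is a submersion. So $S$ is transverse, and $(S,\ev)$ is a local homeomorphism on $\mathscr{T}/K$ by Lemma \ref{lem:moduli}. This property survives stabilization and does not depend on the smooth structure.
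\end{proof}

\subsection{Integer counts}

We use the virtual dimension zero case of the main result of Bai and Xu, which carries out a proposal of Fukaya--Ono and Parker.

\begin{theorem}[{\cite[\S1.1]{BX}}]
Let $\mathscr{E}$ be a complex orbibundle over an effective almost complex orbifold $\mathscr{U}$, with rank equal to the dimension. Let $S$ be a continuous section with compact zero set. Then $S$ can be $C^0$-approximated by \emph{FOP transverse} sections. FOP transversality is a local condition, and on a manifold it is ordinary transversality. A sufficiently close approximation, on a precompact neighbourhood of $S^{-1}(0)$, has finitely many zeros with trivial isotropy. Their signed number $\#S\in\Z$ does not depend on the approximation.
\end{theorem}

The following properties are immediate.
\begin{enumerate}[label=(\arabic*)]
\item\label{c1} $\#S$ is additive under a splitting of the zero set into disjoint compact pieces, and vanishes if there are no zeros.
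\item\label{c2} $\#S$ is unchanged by small perturbations of $S$, hence by homotopies with compact total zero set.
\item\label{c3} An isolated zero at a manifold point contributes its local degree.
\item\label{c4} Suppose $\Pi$ acts on $(\mathscr{U},\mathscr{E},S)$, and freely on the underlying space of $\mathscr{U}$. Then $p$ divides $\#S$.
\end{enumerate}
For \ref{c4}, note that $\mathscr{U}\to\mathscr{U}/\Pi$ is a $p$-fold covering and a local isomorphism of orbifolds. So we may perturb on the quotient and pull back.

\subsection{Proof of Theorem \ref{thm:structure}\ref{Sc}}

Let $m_0=(z_0,q)\in M$ for some $z_0\in S^2$, and let $m_1\in M$ be a point with $r>r_1$. Choose an open subset $O\cong\C^{n+1}$ of $M$ containing both points, with coordinates in which $m_0=0$ and $\Pi$ acts complex linearly near $0$. This is possible because $M$ is connected. Put $m_\tau=\tau m_1$ for $\tau\in[0,1]$.

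By Lemma \ref{lem:moduli}, the preimage of this segment in $\mathscr{M}$ is compact. Apply Proposition \ref{prop:chart} to an invariant precompact neighbourhood of it. Over $\ev^{-1}(O)\subset\mathscr{U}$ consider the sections:
\[
S_\tau=S\oplus(\ev-m_\tau)\quad\text{of}\quad\mathscr{E}\oplus\C^{n+1}.
\]
Their total zero set is compact, and $S_1$ has no zeros. So $\#S_0=\#S_1=0$ by \ref{c1} and \ref{c2}.

On the other hand, $S_0$ is equivariant near its zero set. By Lemma \ref{lem:moduli}, its only $\Pi$-fixed zero is the constant section at $q$, marked at $z_0$. This zero is isolated and contributes $\pm1$, by Proposition \ref{prop:chart} and \ref{c3}. The other zeros form a compact set on which $\Pi$ acts freely, because $p$ is prime. Then $\Pi$ acts freely on a neighbourhood of that set, which contributes a multiple of $p$ by \ref{c4}. Thus $\#S_0\equiv\pm1\pmod p$, a contradiction.\qed

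\section{Curves of higher genus}

In this section we prove Theorem \ref{thm:structure}\ref{Sd}. Let $\Pi\subset G$ have order $p$, let $q$ be an isolated fixed point of $\Pi$, and put $\kk=\Z/p$. Now the core is compact, $\sigma=0$, and there are no sphere bubbles. We only need $J$ to be $\Pi$-invariant. We take it to be linear on an equivariant Darboux ball around $q$. On this ball $\Pi$ acts freely away from $q$.

We use the standard transversality, gluing and orientation theory for Floer's equation on families of punctured surfaces \cite{Seidel,Ritter}. For a generic slope $T>0$, choose a regular Floer datum $(H_t,J_t)$ equal to $(Tr,J)$ outside a compact set. It need not be invariant. Let $\mathrm{CF}$ be its Floer complex over $\kk$, generated by contractible orbits.

A \emph{cap} is a plane carrying this datum on its end, and carrying the Reeb disc connection $T\beta(s)r\,dt$ outside a compact subset of $W$. Counting solutions on a regular cap gives an even cycle $\mathbf{e}\in\mathrm{CF}$, which represents the unit. Since $\mathrm{SH}(W;\kk)=0$, we can fix $T$ so large that:
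\begin{equation}\label{eq:exact}
\mathbf{e}=\bd \mathbf{f}\quad\text{for some odd }\mathbf{f}\in\mathrm{CF}.
\end{equation}

\begin{proposition}\label{prop:genus}
If $k\ge1$ and $R_{-kT-1}\in\PP_h$, then $k\le2nh$.
\end{proposition}

This implies \ref{Sd} with $C=2nT$. Indeed, if $R_s\in\PP_h$ then $R_{ms}\in\PP_{mh}$ for all $m\ge1$. By the proposition and \ref{Sb}, $ms>-(2nmh+1)T-1$. Now let $m\to\infty$.

\subsection{An equivariant count}

Suppose $R_{-kT-1}\in\PP_h$. Using a flat sphere with holes, attach $k$ Reeb discs $D_1,\dots,D_k$ with holonomy $R_T$ and one with holonomy $R_1$. We obtain an admissible connection on a closed surface $\Sigma$ of genus $h$. Take the disc $U$ of Proposition \ref{prop:estimate} inside the last Reeb disc, and fix $z_0\in U$.

A \emph{datum} is a triple obtained from $(j,\XX,J)$ by changing $j$ in the interiors of the $D_i$, and changing $\XX$ and $J$ on a compact subset of $(U\cup\bigcup D_i)\times W$. Here $J$ may depend on the point of $\Sigma$, and remains tame. Data form a contractible space on which $\Pi$ acts. A \emph{solution} is a map $u$ which solves \eqref{eq:CR} for the datum, is trivial on $\pi_1$, and has $u(z_0)=q$. Since $W$ is aspherical, $\int u^*\omega=0$.

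\begin{lemma}\label{lem:compact}
For a compact family of data, the solutions have bounded energy and lie in a compact set. This remains true if, in some of the $D_i$, we insert necks of arbitrary length or infinite ends, carrying a $\Pi$-translate of $(H_t,J_t)$.
\end{lemma}

\begin{proof}
The data are unchanged on the annuli, so Step 1 of Proposition \ref{prop:estimate} is unaffected. In Step 2, a compactly supported change only alters the bounded coefficients of $Q(u)$. On the necks and ends, replace $\chi A$ in \eqref{eq:remainder} by the translate of $H_t\,dt$. Then $F_A$ and $Q(u)$ vanish there. Stokes' theorem now produces the actions of the asymptotic orbits. These are bounded, because there are finitely many orbits and $W$ is aspherical. So \eqref{eq:energy} holds.

Steps 3 and 4 bound $r(u)$ on the complement of the $D_i$, using a slightly larger fixed subsurface. On $D_i$, where $r(u)$ is large, we have $-dr(u)\circ j=\lambda(Du)$ and $F_A\ge0$. So $r(u)$ is subharmonic there by \eqref{eq:identity}, and the maximum principle completes the bound.
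\end{proof}

Let $\mathsf{S}$ be the cone on $\Pi$. It is a star with centre $o$, and with an edge $\epsilon_a$ ending at a leaf $e_a$ for each $a\in\Pi$. Let $E\subset\mathsf{S}^k$ be the cubical complex of points with at least one coordinate at a leaf. It is the $k$-fold join of $\Pi$, so it is $(k-2)$-connected and $\Pi$ acts freely on it.

Choose an equivariant family of data over $E$, smooth on each cell. Since $\Pi$ permutes the cells freely, we can make it regular on every cell by perturbing $\XX$ over $U$. The signed count of isolated pairs $(\eta,u)$ over each cell is an invariant cellular cochain $\Psi$. By Lemma \ref{lem:compact} and the usual study of one-dimensional moduli spaces, $\Psi$ is a cocycle, and its class
\[
[\Psi]\in H^*(E/\Pi;\kk)
\]
does not depend on the family. We do not require $\Psi$ to be homogeneous. Proposition \ref{prop:genus} follows from the next two lemmas.

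\subsection{Localization}

\begin{lemma}
If $k>2nh$, then $[\Psi]\ne0$.
\end{lemma}

\begin{proof}
Start from the invariant datum $(j,\XX,J)$. Near the constant solution $u_0\equiv q$, the equation is $\bar\bd u=0$ for maps to $\C^n$ with $u(z_0)=0$. So $u_0$ is isolated, and the other solutions form a compact set $Z$.

By unique continuation, each $u\in Z$ sends some point of $U$ into the punctured Darboux ball, where $\Pi$ acts freely. It follows that $\Pi$ acts freely on $Z$. It also follows that a small \emph{invariant} perturbation of $\XX$, compactly supported in the product of $U$ with the punctured ball, makes $Z$ regular. After this perturbation $Z$ is a closed oriented manifold, with components of possibly different dimensions. The action on it is free and preserves orientation.

Choose an $h$-dimensional complex space $V_0$ of $(0,1)$-forms supported in $U$ which is complementary to the image of $\bar\bd$. Put $V=V_0\otimes_\C T_qW$. Let $\nu:E\to V$ be an equivariant map transverse to $0$ on each cell. Add $\delta\nu(\eta)$ to $\XX$, cut off invariantly near $q$, with $\delta>0$ small.

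Near $u_0$ the equation becomes $\bar\bd u=\delta\nu(\eta)$. Its solutions are the pairs $(\eta,u_0)$ with $\nu(\eta)=0$. They are regular and contribute, up to sign, the Euler cocycle of $V$. The manifold $Z$ persists as a fibre bundle over $E$. It contributes only at vertices, where it gives the signed number of isolated points of $Z$. That number is divisible by $p$.

So $\pm[\Psi]$ is the pullback of the Euler class of $V$ in $H^{2nh}(B\Pi;\kk)$. As $q$ is isolated, $V$ is a sum of $nh$ non-trivial characters. Its Euler class is therefore a non-zero multiple of $x^{nh}$, where $x\in H^2(B\Pi;\kk)$ is a generator, and $x$ is not nilpotent. Since $E$ is $(k-2)$-connected, pullback to $E/\Pi$ is injective in degrees at most $k-1$.
\end{proof}

\subsection{Vanishing}

\begin{lemma}
$[\Psi]=0$.
\end{lemma}

\begin{proof}
We use a family in which the $i$th coordinate $\eta_i\in\mathsf{S}$ controls the datum on $D_i$. At $o$ we use the original invariant datum. Along the edge of the identity element, we first deform it into the regular cap, attached by a neck carrying $(H_t,J_t)$. We then let the length of the neck tend to infinity as $\eta_i$ approaches the leaf. Along $\epsilon_a$ we use the image of this path under $a$.

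If the coordinates $\eta_i$, $i\in I$, are leaves, we discard the caps which have broken off. This leaves a surface with input punctures indexed by $I$. We make the family regular by an equivariant perturbation over $U$, chosen cell by cell and consistently with breaking.

Let $\mathbb{A}$ be the complex of $\kk[\Pi]$-modules with $\kk$-basis $o,e_a$ in degree $0$ and $\epsilon_a,f_a$ in degree $1$, and with:
\[
\bd\epsilon_a=e_a-o,\qquad\bd f_a=e_a .
\]
Let $\mathbb{A}_0$ be the acyclic subcomplex spanned by the $e_a$ and $f_a$. Define:
\[
\mathbb{B}=\ker\big(\mathbb{A}^{\otimes k}\to(\mathbb{A}/\mathbb{A}_0)^{\otimes k}\big).
\]
A basis of $\mathbb{B}$ consists of the tensors with at least one factor $e_a$ or $f_a$. The group $\Pi$ permutes this basis freely. The map above is a surjective quasi-isomorphism, so $\mathbb{B}$ is acyclic. A bounded acyclic complex of free modules is contractible, so every invariant cocycle on $\mathbb{B}$ is the coboundary of an invariant cochain. The tensors with no factor $f_a$ span the cellular chain complex $C_*(E)\subset\mathbb{B}$.

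We define an invariant cochain $\Phi:\mathbb{B}\to\kk$. A basis tensor determines a cell of $E$, by replacing each $f_a$ with $e_a$. Let $\Phi$ count the isolated solutions over this cell. At a puncture labelled $e_a$ we use the input $a\mathbf{e}$, and at a puncture labelled $f_a$ we use the input $a\mathbf{f}$. Both lie in the Floer complex of the translated datum.

By Lemma \ref{lem:compact}, the one-dimensional moduli spaces have three kinds of ends:
\begin{itemize}
\item some $\eta_i$ reaches $o$;
\item some $\eta_i$ reaches a leaf $e_a$, and a cap breaks off, which inserts $a\mathbf{e}$;
\item a Floer cylinder breaks off at a puncture, which applies the Floer differential to the input.
\end{itemize}
With the Koszul signs, the first two kinds give the terms $\bd\epsilon_a=e_a-o$. The third gives $\bd f_a=e_a$ and $\bd e_a=0$, by \eqref{eq:exact}. Hence $\Phi\circ\bd=0$, and $\Phi$ is the coboundary of an invariant cochain. The same is then true of its restriction to $C_*(E)$.

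Finally, stop every edge of $\mathsf{S}$ at a large finite neck length. This gives an equivariant family of data on the closed surface, parametrized by a copy of $E$. By compactness and gluing, its isolated solutions correspond to the isolated broken configurations counted by $\Phi|_{C_*(E)}$. So $\Phi|_{C_*(E)}$ represents $[\Psi]$, and $[\Psi]=0$.
\end{proof}

\section{Verification of the axioms}\label{sec:axioms}

We use two elementary comparisons. Every $\varphi$ satisfies $R_{-a}\le\varphi\le R_a$ for large $a$. Every positive isotopy $P_s$ satisfies $R_{as}\le P_s\le R_{bs}$ for small $s\ge0$ and some $0<a<b$. Recall also that $\le$ is invariant under left and right multiplication.

\subsection{The spectral invariants}

We prove Theorem \ref{thm:A}, with $c_R$ defined by \eqref{eq:cR}. By Theorem \ref{thm:structure}\ref{Sa}, \ref{Sb} and \ref{Sc}, the set $\PP_0$ is upward closed for $\le$, and it contains $R_s$ exactly when $s\ge0$. So the set of $s$ in \eqref{eq:cR} is a half-line, and $c_R$ is finite.

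Properties \ref{R2} and \ref{R4} follow at once. The definition gives $c_R(R_s\varphi)=c_R(\varphi)+s$, which with \ref{R2} implies \ref{R3}. Property \ref{R5} follows from \ref{Sa} and the identity:
\begin{equation}\label{eq:product}
(\varphi\psi)^{-1}R_{s+s'}=\psi^{-1}(\varphi^{-1}R_s)\psi\cdot\psi^{-1}R_{s'} .
\end{equation}

For spectrality, let $c=c_R(\varphi)$ and suppose $\varphi^{-1}R_c\notin\Disc_W$. For small $\delta>0$, the path $\varphi^{-1}R_s$ with $|s-c|\le\delta$ avoids $\Disc_W$. Hence $\varphi^{-1}R_{c+\delta}\preceq\varphi^{-1}R_{c-\delta}$. The left side lies in $\PP_0$, so the right side does too, by \ref{Sb}. This contradicts the definition of $c$.

A contractible positive loop would give $R_\epsilon\le\id$ for small $\epsilon>0$. This is impossible, since $c_R(R_\epsilon)=\epsilon$. So $Y$ is orderable.\qed

\subsection{Prequantization spaces}\label{sec:preq}

We prove Corollary \ref{cor:preq}. The class $f\in\pi_1(Y)$ of the fibre is central and non-trivial. Choose a prime $p$ dividing its order, or any prime if the order is infinite. Let $\tilde Y\to Y$ be the covering with deck group $G=\pi_1(Y)/\langle f^p\rangle$. In this group $f$ has order $p$.

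The Reeb flow $R$ of $\alpha$ lifts to a free action of $\R/p\Z$ on $\tilde Y$. This action commutes with $G$, its time-one map is $f$, and its quotient is the universal cover $\tilde B$. Let $W$ be the symplectic cut of $([1/2,\infty)\times\tilde Y,d(r\alpha))$, obtained by collapsing the circles at $r=1/2$. It is a smooth complex line bundle over $\tilde B$, and a weak $G$-filling of $Y$. The element $f$ fixes the zero section. So Theorem \ref{thm:A} applies.

As in \cite{FPR,CKZ}, periodicity of $R$ turns $c_R$ into an integer invariant. Put $\mu(\varphi)=\lfloor-c_R(\varphi^{-1})\rfloor$. The function inside the floor is monotone and equals $s$ at $R_s$. It is continuous along smooth paths, because nearby elements $\varphi,\psi$ satisfy $R_{-\delta}\varphi\le\psi\le R_\delta\varphi$ with $\delta$ small. This gives \ref{G1} through \ref{G4}.

If $c_R(\varphi^{-1})$ is an integer $m$, then $\varphi R_m$ lies on the discriminant. So does $\varphi$, because $R_m$ covers the identity map. This gives \ref{G5}.\qed

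\subsection{The quasimorphism}\label{sec:quasi}

We prove Theorem \ref{thm:B}. The function $\ell$ of \eqref{eq:ell} is sub-additive by \eqref{eq:product}, and $\ell(R_s)=s$ by \ref{Sd}. It is finite, since $-\ell(\varphi^{-1})\le\ell(\varphi)<\infty$. By \ref{Sa} it is at most $C$ on commutators. So multiplying by a commutator changes $\ell$ by at most $C$.

\begin{lemma}
There is a homogeneous quasimorphism $\vartheta\le\ell$ of defect at most $C$ with $\vartheta(R_s)=s$.
\end{lemma}

\begin{proof}
For a formal sum $b=\sum_{i=1}^Nn_i[\varphi_i]$ with $n_i\in\Z$, set:
\[
\Lambda(b)=\lim_{m\to\infty}\frac1m\,\ell(\varphi_1^{mn_1}\cdots\varphi_N^{mn_N}).
\]
Permuting the factors in a product of $N$ elements changes it by at most $N^2$ commutators. So the values of $\ell$ above are sub-additive in $m$ up to a bounded error. They are also bounded below by a linear function of $m$. Hence the limit exists and is finite.

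The same observation shows that $\Lambda(b)$ is independent of how $b$ is written, and that $\Lambda(b+b')\le\Lambda(b)+\Lambda(b')$. Also $\Lambda(mb)=m\Lambda(b)$ for integers $m\ge0$. Extend $\Lambda$ to rational combinations. The Hahn--Banach theorem gives a real-valued $\mathbb{Q}$-linear functional $\vartheta\le\Lambda$. Write $\vartheta(\varphi)$ for $\vartheta([\varphi])$; then $\vartheta\le\ell$.

Since $\Lambda(\pm[R_s])=\pm s$, we have $\vartheta(R_s)=s$. Since $\Lambda$ vanishes on $\pm([\varphi^m]-m[\varphi])$, the function $\vartheta$ is homogeneous. By induction, $(\varphi\psi)^m$ and $\varphi^m\psi^m$ differ by at most $m$ commutators. So $\Lambda\le C$ on $\pm([\varphi\psi]-[\varphi]-[\psi])$, which bounds the defect.
\end{proof}

If $\psi\preceq\varphi$, then $\psi^{-1}\varphi\in\PP_1$ by \ref{Sb}. Hence $\vartheta(\varphi^{-1}\psi)\le\ell(\varphi^{-1}\psi)\le C$, and so $\vartheta(\psi)\le\vartheta(\varphi)+2C$. The function
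\[
\mu_0(\varphi)=\big\lfloor\,\sup\{\vartheta(\psi):\psi\preceq\varphi\}\,\big\rfloor
\]
is therefore monotone for $\preceq$ and at bounded distance from $\vartheta$. Define:
\[
\mu(\varphi)=\lim_{s\to0+}\big(\mu_0(R_s\varphi)-\mu_0(R_s)\big).
\]
Both terms are monotone and integer valued in $s$, so they are constant for small $s>0$.

The function $\mu$ is at bounded distance from $\vartheta$. So it is a quasimorphism with homogenization $\vartheta$, and \ref{G4} holds. Properties \ref{G1} and \ref{G3} are clear. Property \ref{G2} holds for $P_s=R_s$ by construction, and for general $P_s$ by comparison.

If $\varphi\notin\Disc_W$, then $\mu_0(R_s\varphi)=\mu_0(\varphi)$ for small $s$. Moreover $\mu_0$ is constant along paths avoiding $\Disc_W$. This proves the strengthened form of \ref{G5}.

The homogenization $\vartheta$ is monotone, because $\varphi\le\psi$ implies $\varphi^m\le\psi^m$. Its vanishing property follows as in \cite{BZ}. Let $\varphi_t$ be an isotopy supported in a compact set which is displaced by $\psi\in\GG$. A discriminant point solves $2n$ equations on a manifold of dimension $2n-1$, so after a small perturbation $\psi$ has none. Then $\psi\varphi_t^m$ has none, for any $t$ and $m$: it moves every point of the compact set, and agrees with $\psi$ outside it. Thus $\mu(\psi\varphi_1^m)=\mu(\psi)$ for all $m$, and $\vartheta(\varphi_1)=0$.\qed

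\end{document}
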